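# The minimalist conjecture for short quadratic twists of almost all elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that half of the curves $dy^2=x^3+Ax+B$ have $2^\infty$-Selmer corank 0 and half have corank 1, when $(A,B)$ has height at most $X$ and $1\le d\le H$, for any $H\ge\exp((\log\log X)^4)$. In particular, 100% of the curves in this non-isotrivial family have rank at most one. We also construct non-isotrivial families of generic rank 0 in which the proportion of fibres of corank 1 is as close to 1 as we wish.

## 1. Introduction

Let $\mathcal E(X)$ be the set of elliptic curves $E:y^2=x^3+Ax+B$ with $A,B\in\mathbb Z$ and $\max(4|A|^3,27B^2)\le X$, such that no prime has both $p^4\mid A$ and $p^6\mid B$. It has $\asymp X^{5/6}$ elements. Write
$$\Delta=4A^3+27B^2,\qquad E^d:\ dy^2=x^3+Ax+B,\qquad \rho(E)=\operatorname{corank}_{\mathbb Z_2}\mathrm{Sel}_{2^\infty}(E/\mathbb Q).$$
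Then $\operatorname{rank}E(\mathbb Q)\le\rho(E)$. The *minimalist conjecture* predicts that, in a family of generic rank zero, 100% of the fibres have rank 0 or 1.

**Previous results.**

* For a *fixed* curve $E$, Smith [Sm1, Sm2] proved that $\rho(E^d)$ takes each of the values 0 and 1 with density $1/2$. This family is isotrivial, and the range of $d$ must be sufficiently large in terms of $E$.
* For the family $\mathcal E(X)$, Bhargava and Shankar [BS2] proved that at least 83.75% of curves have rank at most 1, and at least 20.62% have rank 0.
* For other fibrations there are moment bounds [KPS, KS], positive proportions for random isotrivial surfaces [Bo], and infinitely many fibres of minimal rank in special cases [Zy].

I know of no non-isotrivial family, with parameters in polynomially related ranges, for which the density-one statement was known.

**New results.**

**Theorem A.** *Let $\varepsilon>0$ and let $X$ be large in terms of $\varepsilon$. All but $\varepsilon|\mathcal E(X)|$ of the curves $E\in\mathcal E(X)$ have the following property. For every $H\ge\exp((\log\log X)^4)$ and each $r\in\{0,1\}$,*
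$$\Bigl|\frac1H\#\{1\le d\le H:\rho(E^d)=r\}-\frac12\Bigr|\le\varepsilon .$$

Negative $d$ are covered by the symmetry $B\mapsto-B$. Taking $H=X^{1/6}$ gives the following.

**Corollary.** *Order the curves $dy^2=x^3+Ax+B$ by $\max(d^6,4|A|^3,27B^2)$. Then 50% have $\rho=0$ and 50% have $\rho=1$. In particular, 100% have rank at most 1.*

Twisting by $\Delta$ removes the multiplicative reduction from the family. This produces the parity bias studied by Bettin, David and Delaunay [BDD]. The resulting family still has generic rank 0, because it is a twist of a curve over $\mathbb Q(A,B)$ by the independent variable $\Delta d$.

**Theorem B.** *Let $X\to\infty$ and $H\ge\exp((\log X)^{2/3})$. Consider the triples $(A,B,d)$ with $E\in\mathcal E(X)$ and $1\le d\le H$.*

1. *A proportion $1-o(1)$ of them satisfy $\rho(E^{\Delta d})\le1$.*
2. *For each $\varepsilon>0$ and $r\in\{0,1\}$ there is a fixed residue class of triples, of positive density, in which a proportion at least $1-\varepsilon-o(1)$ of the triples with $A>0$ satisfy $\rho(E^{\Delta d})=r$.*

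Both theorems are unconditional. The preprint [O1] states that $\rho(E)\le1$ implies that the rank and the analytic rank equal $\rho(E)$, and [O2] states that it implies the full Birch–Swinnerton-Dyer formula. Granting these, $\rho$ can be replaced by the rank above, and the Birch–Swinnerton-Dyer conjecture holds for 100% of the curves in both families. Our proofs do not use [O1] or [O2]. We do not treat $H=1$ or one-parameter families.

**Method.** The key idea of [BDD], which builds on Helfgott [He], is to arrange that primes dividing the discriminant only once have no effect. The root number is then governed by a few primes, where it can be prescribed. Theorem B(2) uses this idea directly. The proof of Theorem A has a similar feature, with Selmer conditions in place of root numbers. Simple prime factors of $\Delta$ are invisible to twisting (Lemma 3(ii)), and we freeze the twist at the few other bad primes. This is why $d$ may have far fewer prime factors than $\Delta$.

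The main new step is to show that, for a multiquadratic field $K$ of bounded degree, the Galois module $\mathrm{Sel}_2(E^d/K)$ usually forces most twists by characters of $K$ to have corank at most 1. We therefore never compute a higher Cassels–Tate pairing.

Boxes and cubes of twists are ideas of Smith [Sm1]. Adding one prime at a time follows Swinnerton-Dyer, Mazur–Rubin [MR] and Klagsbrun–Mazur–Rubin [KMR]. The divisibility of iterated differences in $\mathbb Z_2[G]$ is also used in [O1, BT], to transfer non-vanishing of $L$-values.

## 2. Zeros of group ring elements

Let $G$ be a finite elementary abelian 2-group, and put $\Lambda=\mathbb Z_2[G]$ and $\bar\Lambda=\mathbb F_2[G]$. Both rings are local. For $f=\sum c_gg\in\Lambda$ and a character $x\in\hat G$, put $f(x)=\sum c_gx(g)$. For $u\in\bar\Lambda$ define
$$z(u)=\max_{f\in\Lambda\text{ lifting }u}\ \Pr_{x\in\hat G}\,[f(x)=0].$$
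Then $z(1)=0$, and $z$ is unchanged on multiplying $u$ by a unit. Let $\zeta(G)$ be the mean of $z(u)$ over $u\in\bar\Lambda$.

**Lemma 1.** *$\zeta(G)\to0$ as $|G|\to\infty$.*

*Proof.* Let $e(y)=\exp(2\pi iy)$ on $\mathbb Q_2/\mathbb Z_2$, and let $v$ be the 2-adic valuation. For $y\in\mathbb Z_2$ and $j\ge1$,
$$1_{v(y)>j}-1_{v(y)=j}=2^{-j}\sum_{a\bmod 2^{j+1},\ a\text{ odd}}e(ay/2^{j+1}).\tag{1}$$

Let $f=\sum c_gg$ lift $u$, and write $\partial_hf(x)=f(hx)-f(x)$. For $\mathbf h=(h_1,\dots,h_j)\in\hat G^j$, let $C(\mathbf h)$ be the set of $g$ with $h_i(g)=-1$ for all $i$. Then
$$\partial_{h_1}\cdots\partial_{h_j}f(x)=\sum_gc_gx(g)\prod_i(h_i(g)-1)\equiv2^j\sum_{g\in C(\mathbf h)}c_g\pmod{2^{j+1}}.$$
For odd $a$, applying Cauchy–Schwarz $j$ times (the Gowers norm inequality) gives
$$\bigl|\mathbb E_x\,e(af(x)/2^{j+1})\bigr|^{2^j}\le\beta_j(u):=\mathbb E_{\mathbf h}(-1)^{\sum_{g\in C(\mathbf h)}c_g}.$$
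The right side depends only on $u$. By (1),
$$\Pr[f(x)=0]\le\Pr[v(f(x))=j]+\beta_j(u)^{2^{-j}}.$$
The events $v(f(x))=j$ are disjoint. Averaging over $1\le j\le n$ therefore gives
$$z(u)\le\frac1n+\frac1n\sum_{j\le n}\beta_j(u)^{2^{-j}}.$$

The mean of $\beta_j(u)$ over $u$ is the probability that $C(\mathbf h)$ is empty. This is at most $2^j/|G|$, because $C(\mathbf h)$ is nonempty when the $h_i$ are independent. By Jensen's inequality, $\limsup\zeta(G)\le1/n$ for every $n$. ∎

**Lemma 2.** *Let $G=G'\times G''$ and $D,C\in\bar\Lambda$. Let $D'$ be the image of $D$ in $\mathbb F_2[G']$. For uniform $u\in\bar\Lambda$,*
$$\mathbb E_u\,z(uD+C)\le z(D')+2^{|G'|}\zeta(G'').$$

*Proof.* Call $Z\subset\hat G'$ *large* if its density exceeds $z(D')$. For such $Z$, let $I_Z\subset\mathbb Z_2[G']$ be the ideal of elements vanishing on $Z$. The quotient by $I_Z$ is torsion-free, and no lift of $D'$ lies in $I_Z$. So there is a linear form $\lambda_Z:\mathbb Z_2[G']\to\mathbb Z_2$ which kills $I_Z$ and whose reduction sends $D'$ to 1.

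Extend it to a $\mathbb Z_2[G'']$-linear map $\lambda_Z:\Lambda\to\mathbb Z_2[G'']$. Then $\bar\lambda_Z(D)$ has augmentation 1, so it is a unit. Hence $\bar\lambda_Z(uD+C)$ is uniform in $\mathbb F_2[G'']$.

Let $f$ lift $uD+C$ and let $x''\in\hat G''$. If the zero set of $f(\,\cdot\,,x'')$ is a large set $Z$, then $(\lambda_Zf)(x'')=0$. Therefore
$$z(uD+C)\le z(D')+\sum_{Z\text{ large}}z\bigl(\bar\lambda_Z(uD+C)\bigr).$$
Now take expectations. ∎

## 3. Selmer groups

Assume that $V=E[2]$ has Galois image $S_3$, and identify $E^d[2]$ with $V$. The *type* of a Galois element $\sigma$ is $\dim V^\sigma$. The type of a prime $p\nmid6\Delta$ is that of its Frobenius. Types $0,1,2$ have proportions $\frac13,\frac12,\frac16$ in $S_3$.

For a local field $F$ and $a\in F^\times/F^{\times2}$, let $\mathcal L(a)\subset H^1(F,V)$ be the Kummer image of $E^a(F)$. It is its own annihilator under local duality. In odd residue characteristic, both $\mathcal L(a)$ and the unramified subgroup $H^1_{\rm ur}$ have dimension $\dim V^{G_F}$. Over any $\mathbb Q_v$ we have $\dim\mathcal L(a)\le3$.

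**Lemma 3.** *Let $F/\mathbb Q_p$ be finite, with $p\ge5$.*

(i) *If $V^{G_F}=0$, then $H^1(F,V)=0$.*

(ii) *If $F/\mathbb Q_p$ is unramified, $p^2\nmid\Delta$ and $a$ is a unit, then $\mathcal L(a)=H^1_{\rm ur}$.*

(iii) *If $F/\mathbb Q_p$ is unramified, $p\nmid\Delta$ and $a$ has odd valuation, then $H^1(F,V)=\mathcal L(a)\oplus H^1_{\rm ur}$. If also $F=\mathbb Q_p$ and $p$ has type 1, then $\mathcal L(a)$ is the same for both such classes $a$.*

(iv) *If $F=\mathbb Q_p$ and $p\,\|\,\Delta$, then $\mathcal L(a)=H^1_{\rm ur}$ for at least one of the two classes $a$ of odd valuation. All the $\mathcal L(a)$ have dimension 1.*

*Proof.* Part (i) follows from the dimensions above. In (ii) the reduction is good or of type $I_1$, so the component group is trivial and $E^a(F^{\rm ur})$ is 2-divisible. Thus $\mathcal L(a)\subset H^1_{\rm ur}$, and the dimensions agree.

For $P\in V^{G_F}$, let $\delta_a(P)\in\mathcal L(a)$ be its Kummer class on $E^a$. Computing with a half of $P$ gives
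$$\delta_a(P)=\delta_1(P)+\chi_aP,$$
where $\chi_a:G_F\to\mathbb F_2$ is the quadratic character of $a$. In (iii) and (iv), $\delta_1(P)$ is unramified by (ii).

In (iii), $\chi_aP$ is ramified whenever $P\ne0$. Counting dimensions gives the direct sum and shows that the $\delta_a(P)$ fill $\mathcal L(a)$. Multiplying $a$ by a non-square unit adds the unramified class with value $P$ at Frobenius. For type 1 this class is zero, since $P\in(\mathrm{Fr}-1)V$.

In (iv), $G_F$ acts on $V$ through a transposition, cut out by the ramified extension $F(\sqrt{-\Delta})$. Let $P$ be the nonzero fixed point. Then $\chi_{-\Delta}P$ is the coboundary of either other nonzero point. For a non-square unit $u$, the class $\chi_uP$ generates $H^1_{\rm ur}$. So $\delta_{-\Delta}(P)$ and $\delta_{-u\Delta}(P)$ are distinct and unramified, and one of them generates $H^1_{\rm ur}$. ∎

We use Poitou–Tate duality [Mi, I.4.10] in the following form.

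**(PT)** Take a Selmer group for $V$ defined by self-dual local conditions, and drop the conditions at a finite set $T$ of places. The image of the resulting group in $\bigoplus_{v\in T}H^1(F_v,V)$ is its own annihilator.

**Lemma 4.** *Take such a Selmer group over $\mathbb Q$, of dimension $r$, with the unramified condition at a prime $q$ of type $t$. Replace that condition by $\mathcal L(a)$, where $a$ has odd valuation. The new dimension is at most $r+t$. It equals $r-t$ if the old group surjects onto $H^1_{\rm ur}(\mathbb Q_q,V)$.*

*Proof.* By (PT), the relaxed group has image of dimension $t$ at $q$. This gives the first claim. In the surjective case the image is $H^1_{\rm ur}$, which meets $\mathcal L(a)$ trivially. ∎

**Lemma 5.** *Let $K$ be a number field with $\mathrm{Gal}(K(V)/K)=S_3$. Any $n$ linearly independent classes in $H^1(K,V)$ restrict to a surjection $G_{K(V)}\to V^n$.*

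*Proof.* The image is an $S_3$-submodule of $V^n$. Since $V$ is absolutely irreducible, a proper submodule is killed by a nonzero $\mathbb F_2$-combination of the coordinates. The same combination of the classes then lies in $H^1(S_3,V)=0$, a contradiction. ∎

For a finite $\bar\Lambda$-module $\mathcal N$, consider all isomorphisms
$$\mathcal N\cong\{v\in\bar\Lambda^m:vM=0\},\qquad M\in\mathrm{Mat}_m(\bar\Lambda),\quad m\ge1.$$
Let $\theta(\mathcal N)$ be the least value of $z(D)$, as $D$ runs over the minors of size $m-1$ of all such $M$. Put $\theta(\mathcal N)=1$ if there is no such $M$. The empty minor is 1, so $\theta(0)=0$.

**Lemma 6.** *Let $K/\mathbb Q$ have Galois group $G$, and let $E'$ be a quadratic twist of $E$. The proportion of $x\in\hat G$ for which the twist of $E'$ by $x$ has $\rho\ge2$ is at most $\theta(\mathrm{Sel}_2(E'/K))$.*

*Proof.* Let $\mathcal X$ be the Pontryagin dual of $\mathrm{Sel}_{2^\infty}(E'/K)$. By restriction and corestriction, the $x$-eigenspace of $\mathcal X\otimes\mathbb Q_2$ has dimension equal to the corank of the twist by $x$.

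Since $E'(K)[2]=0$, the module $\mathcal X/2\mathcal X$ is dual to $\mathrm{Sel}_2(E'/K)$. Given $M$ as above, self-duality of $\bar\Lambda$ yields $\mathcal X/2\mathcal X\cong\bar\Lambda^m/M\bar\Lambda^m$. By Nakayama's lemma, the quotient map lifts to a surjection $\Lambda^m\to\mathcal X$. Each column of $M$ lifts to an element of its kernel. Thus $\mathcal X$ is a quotient of $\operatorname{coker}\tilde M$ for some lift $\tilde M$ of $M$.

If the $x$-eigenspace has dimension at least 2, then all minors of size $m-1$ of $\tilde M(x)$ vanish. The claim follows from the definition of $z$. ∎

## 4. Constants and typical curves

Fix $0<\varepsilon<1$ and put $s=\lceil75/\varepsilon\rceil$. By Lemma 1, choose elementary abelian 2-groups
$$G_1=1,\qquad G_{i+1}=G_i\times G_i'',\qquad 2^{|G_i|}\zeta(G_i'')\le\varepsilon/s.\tag{2}$$
Put $G=G_s\cong\mathbb F_2^k$ and $Q=6\cdot2^k\cdot4^{s2^k}$. Constants may depend on $\varepsilon$ unless they are called absolute.

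We need one deep analytic input.

**Theorem** (Lemke Oliver–Smith [LS, Definition 1.8 and Theorem 1.9]). *Fix $Q$ and $0<\alpha<1$. There are $\gamma,C>0$, and a set of "bad" fields, with the following properties.*

* *There are $O(T^{2\alpha})$ bad fields of degree at most $Q$ and absolute discriminant at most $T$.*
* *If $L\ne\mathbb Q$ is Galois of degree at most $Q$ and is not bad, then every faithful irreducible character $\chi$ of $\mathrm{Gal}(L/\mathbb Q)$ satisfies*
$$\sum_{p\le y}\chi(\mathrm{Fr}_p)\ll y\,e^{-\gamma\sqrt{\log y}}\qquad\text{for }y\ge(\log|\mathrm{disc}\,L|)^C,\tag{3}$$
*where the sum is over unramified primes.*

Let $\mu(L)$ be the product of the primes ramified in $L$. Then $|\mathrm{disc}\,L|\le(Q\mu(L))^Q$ by [Se, Proposition 6]. Take $\alpha=1/(20Q)$. The bad fields of degree at most $Q$ then give only $O(T^{1/10})$ values $\mu(L)\le T$.

Let $\mathcal M$ be the set of these values that exceed a constant $Z_0$. With $\tau$ the divisor function, we can make
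$$\Sigma=\sum_{\mu\in\mathcal M}\tau(\mu)^2\mu^{-1/6}$$
as small as we wish by enlarging $Z_0$. Call a nonzero integer $N$

* *clean* if no element of $\mathcal M$ divides $N$;
* *regular* if $\gcd(N,\mu)<\mu^{1/3}$ for all $\mu\in\mathcal M$.

Every divisor of a product of three regular integers is clean.

Suppose that $N$ is clean and that $L$ is Galois of degree at most $Q$, unramified at all primes not dividing $N$. Then (3) holds for *every* nontrivial irreducible character of $\mathrm{Gal}(L/\mathbb Q)$, after adjusting the constants. Indeed, such a character is faithful on a Galois subfield $L'$. Either $L'$ is not bad, or $\mu(L')\le Z_0$. There are finitely many fields of the second kind, and the classical Chebotarev theorem with error term applies to them.

The proportion of irregular $d\le H$ is at most $\sum_{\mathcal M}\tau(\mu)\mu^{-1/3}\le\Sigma$. We also need two elementary estimates for $E\in\mathcal E(X)$, with absolute constants:
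$$\Pr[\,e\mid6\Delta\,]\ll\tau(e)e^{-1/2}\quad(e\text{ squarefree}),\tag{4}$$
$$\Pr[\,p^2\mid\Delta\text{ for some }p>R\,]\ll\frac1R+\frac1{\log X}\quad(R\ge3).\tag{5}$$

For (4), note that $e\le12X$ and that, for each $A$, the integer $B$ lies in $O(\tau(e))$ classes modulo $e$.

For (5), note that $p\le\sqrt{2X}$. If $p\nmid A$, then $B$ lies in at most two classes modulo $p^2$, which gives $O(X^{5/6}p^{-2}+X^{1/3})$ pairs. If $p\mid A$ and $A\ne0$, then $p\mid B$, which gives $O(X^{5/6}p^{-2})$ pairs. There are $O(X^{1/2})$ pairs with $A=0$. Summing proves (5).

By (4), $6\Delta$ is irregular with probability $O(\Sigma)$. Fix $Z_0$ so that this probability and $\Sigma$ are both at most $\varepsilon/2$. For a constant $R\ge\max(3,1/\varepsilon)$, call $E\in\mathcal E(X)$ *typical* if:

1. $V$ has Galois image $S_3$;
2. $\dim\mathrm{Sel}_2(E/\mathbb Q)\le R$;
3. $p^2\nmid\Delta$ for all $p>R$;
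4. $|\omega(\Delta)-\log\log X|\le\frac1{100}\log\log X$, where $\omega$ counts prime factors;
5. $6\Delta$ is regular.

Condition 1 holds for almost all $E$ by Hilbert irreducibility. So does condition 4, by Turán's variance argument, since $p\mid\Delta$ has density $1/p$. For condition 2 we use the theorem of Bhargava and Shankar [BS1] that the average of $|\mathrm{Sel}_2(E/\mathbb Q)|$ is 3. For condition 3 we use (5). We may therefore fix $R$ so that, for large $X$, all but $\varepsilon|\mathcal E(X)|$ curves are typical.

## 5. The main estimate

**Proposition 7.** *Let $X$ be large and let $E\in\mathcal E(X)$ be typical. Suppose that either*

(a) *$c=1$ and $H\ge\exp((\log\log X)^4)$, or*

(b) *$c=\Delta$ and $H\ge\exp((\log X)^{2/3})$.*

*Then $\rho(E^{cd})\ge2$ for at most $5\varepsilon H$ integers $1\le d\le H$.*

In the proof, $o(\cdot)$ refers to $X\to\infty$ and is uniform in $E$ and $H$. Put
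$$\ell=\log\log H,\qquad Y=(\log XH)^{\ell^3},\qquad\eta=\exp(-\ell^{5/4}).$$
In case (a), $\log\log Y\le\ell/4+o(\ell)$. In case (b), $\log\log Y=o(\ell)$ and $\omega(\Delta)\le1.515\,\ell$.

### Step 1. Boxes and cells

Cut $(Y,\infty)$ into consecutive intervals $(y,(1+\ell^{-2})y]$. A *box* is a set of integers $d_0\mathcal P_1\cdots\mathcal P_n$. Here $d_0$ has no prime factor above $Y$, and the $\mathcal P_i$ are the sets of primes not dividing $\Delta$ in $n$ distinct intervals. Distinct boxes are disjoint.

All but $o(H)$ of the integers $d\le H$ lie in boxes contained in $[1,H]$ that satisfy
$$\omega(d_0)=\log\log Y+o(\ell),\qquad n=\ell-\log\log Y+o(\ell).\tag{6}$$
Indeed, (6) is the Turán–Kubilius inequality. Two prime factors of $d$, counted with multiplicity, share an interval with probability $O(1/\ell+1/Y)$. A prime above $Y$ divides both $d$ and $\Delta$ with probability at most $\omega(\Delta)/Y$. Finally, the box of $d$ lies in $[1,H]$ if $d\le H(1+\ell^{-2})^{-2\ell}$ and $n\le2\ell$.

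Since $\log y\ge\ell^3$, the prime number theorem gives $|\mathcal P_i|\gg y/(\ell^2\log y)$. Taking differences in (3) gives the following.

**(Eq)** Let $N$ be clean, with $|N|\le12XH^2$ and with no prime factor in $\mathcal P_i$. Let $L$ be Galois of degree at most $Q$, unramified at primes not dividing $N$. Then the Frobenius class of a uniform $p\in\mathcal P_i$ is within $O(\eta)$, in total variation, of the class of a uniform element of $\mathrm{Gal}(L/\mathbb Q)$. If $L\supset\mathbb Q(V)$, the same holds after conditioning on the type.

Divide each box into *cells* by prescribing the type of each of the $n$ primes. Apply (Eq) to $\mathbb Q(V)$ and use Chebyshev's inequality. After discarding $o(H)$ more integers, we may assume that types $0,1,2$ occur $(\frac13+o(1))n$, $(\frac12+o(1))n$ and $(\frac16+o(1))n$ times.

Fix such a cell, and let $\beta$ be its proportion of irregular integers. For $d$ uniform in the cell, we shall prove
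$$\Pr[\rho(E^{cd})\ge2]\le2\beta+2\varepsilon+o(1).\tag{7}$$
Summing over cells then proves the proposition.

The prime factors of $d/d_0$ are independent. Write $p_0,p_1,\dots$ for those of type 0. Write $q_1,\dots,q_J$ for the others, listing those of type 2 first, and let $t_j$ be the type of $q_j$. The last $s$ of them have type 1, and
$$t_1+\dots+t_J=(\tfrac56+o(1))n.\tag{8}$$

### Step 2. A cube of twists

Let $S_0$ consist of $\infty$, the primes dividing $6cd_0$, and the primes whose square divides $\Delta$. Let $S$ consist of $S_0$ and the $q_j$ of type 2. Put
$$\Xi=\prod_{p\in S,\ p<\infty}\mathbb Z_p^\times/\mathbb Z_p^{\times2}.$$
Legendre symbols identify $\Xi$ with a group that depends only on the cell. Its order is $e^{O(\ell)}$. For an integer $a\neq0$, let $\xi(a)\in\Xi$ record the unit parts $ap^{-v_p(a)}$.

For $1\le i\le k$, choose $p_i'$ uniformly among the possible values of $p_i$ that satisfy $\xi(p_i')=\xi(p_i)$. Make these choices independently. Given the other primes, the pair $(p_i,p_i')$ is exchangeable. So for each $x\subset\{1,\dots,k\}$, the integer
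$$d_x=d\prod_{i\in x}p_i'/p_i$$
is again uniform in the cell. Also $\Pr[p_i'=p_i]\le|\Xi|\,Y^{-1/2}=o(1)$.

Let $\Omega$ be the event that $p_i'\ne p_i$ for all $i$ and that $6\Delta(d/p_0)\,p_1'\cdots p_k'$ is clean. This event does not involve $p_0$. The integer in question divides $6\Delta\cdot d\cdot d_{\{1,\dots,k\}}$. Hence $\Omega$ fails with probability at most $2\beta+o(1)$.

When all $p_i'\ne p_i$, put
$$K=\mathbb Q\bigl(\sqrt{p_1p_1'},\dots,\sqrt{p_kp_k'}\bigr),$$
and identify its Galois group with $G$. Every place of $S$ splits completely in $K$, and only the $p_i$ and $p_i'$ ramify. In particular $\mathrm{Gal}(K(V)/K)=S_3$.

The curves $E^{cd_x}$ are the twists of $E^{cd}$ by the characters of $G$. Averaging over $x$ and using Lemma 6 gives
$$\Pr[\rho(E^{cd})\ge2]\le2\beta+o(1)+\mathbb E\bigl[1_\Omega\,\theta(\mathrm{Sel}_2(E^{cd}/K))\bigr].\tag{9}$$

### Step 3. Freezing the local conditions

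Let $\xi\in\Xi$. For finite $v\in S$, let $a_v$ be the square class with the valuation of $cd$ and with unit part $\xi_v$. Let $a_\infty$ be the sign of $c$. For $q_i$ of type 1, put $a_{q_i}=q_i$.

For $F=\mathbb Q$ or $K$, and $0\le j\le J$, define $\mathcal S_j(F)\subset H^1(F,V)$ by the following self-dual local conditions:

* $\mathcal L(a_v)$ at places above $v\in S_0\cup\{q_1,\dots,q_j\}$;
* $\mathcal L(1)$ at all other places.

Above a prime of type 0 the local cohomology vanishes, by Lemma 3(i), because $K/\mathbb Q$ is a 2-extension. Together with Lemma 3(ii), this shows that the second kind of condition is always the unramified one. We need two facts.

*First, if $\xi=\xi(cd)$, then $\mathcal S_J(K)=\mathrm{Sel}_2(E^{cd}/K)$.* The conditions agree above $S$ by definition, and above primes of type 0 trivially. Consider a prime $q_i$ of type 1. If it splits completely in $K$, Lemma 3(iii) applies. Otherwise all units of $\mathbb Q_{q_i}$ become squares in the completions of $K$. At the remaining places use Lemma 3(ii).

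*Second, if $\mathcal S_j(\mathbb Q)=0$, then $\mathcal S_j(K)=0$.* Otherwise the 2-group $G$ fixes a nonzero class in $\mathcal S_j(K)$. Since $V^{G_K}=0$, this class descends to $H^1(\mathbb Q,V)$. We claim that it then lies in $\mathcal S_j(\mathbb Q)$.

The local conditions clearly descend at completely split places, at primes of type 0, and at unramified primes carrying the unramified condition. There remain the nonsplit $q_i$ of type 1. There restriction respects the decomposition in Lemma 3(iii). It is injective on $H^1_{\rm ur}$, because $1+\mathrm{Fr}$ is injective on $V/(\mathrm{Fr}-1)V$. So the condition descends there too. This proves the claim and gives a contradiction.

Now condition on all the primes except $p_0$, and suppose that $\Omega$ holds. Each nontrivial character of $\Xi$ defines a nontrivial quadratic Dirichlet character. By (Eq), its mean at $p_0$ is $O(\eta)$, unless it is the character of $\mathbb Q(\sqrt{-\Delta})$. That character, if it occurs, is identically 1 at $p_0$.

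Thus $\xi(cd)$ is within $O(|\Xi|\eta)=o(1)$ of uniform on a coset $\Xi_1$ of a subgroup of index at most 2. The coset depends only on the cell. Indeed, the exceptional character involves only coordinates in $S_0$, and its value at each prime factor of $d/d_0$ is determined by the type.

Up to $o(1)$, the expectation in (9) is therefore the average over $\xi\in\Xi_1$ of $\mathbb E[1_\Omega\,\theta(\mathcal S_J(K))]$. In this last expectation $\xi$ is fixed, and the primes have their original joint distribution.

Put $r_j=\dim\mathcal S_j(\mathbb Q)$. Comparison with $\mathrm{Sel}_2(E/\mathbb Q)$ gives
$$r_0\le R+\sum_{v\in S_0}\dim\frac{\mathcal L(a_v)}{\mathcal L(a_v)\cap\mathcal L(1)}.$$

In case (a), this is at most $2\omega(d_0)+O(1)\le(\frac12+o(1))\ell$. By (6) and (8), $\sum t_j\ge(\frac58-o(1))\ell$.

In case (b), apply Lemma 3(iv) and Chebyshev's inequality to the signs $\xi_p$ with $p\,\|\,\Delta$ and $p\nmid6d_0$. For all but a proportion $o(1)$ of $\Xi$, and hence of $\Xi_1$, we get $r_0\le\frac12\omega(\Delta)+o(\ell)\le0.76\,\ell$. Here $\sum t_j\ge0.83\,\ell$.

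To prove (7), it now suffices to fix $\xi$ with $r_0\le\sum t_j-\ell/20$ and to show that
$$\mathbb E[1_\Omega\,\theta(\mathcal S_J(K))]\le2\varepsilon+o(1).\tag{10}$$

### Step 4. The Selmer group vanishes shortly before the end

Let $C_j$ be the event that $N_j=6\Delta d_0q_1\cdots q_j$ is clean. These events decrease with $j$, and they contain $\Omega$.

Condition on $q_1,\dots,q_j$, assume $C_j$, and write $r=r_j$ and $t=t_{j+1}$. By Lemma 5, a nonzero class in $\mathcal S_j(\mathbb Q)$ cuts out a Galois field of degree 24, unramified outside $N_j$. By (Eq), the class vanishes at $q_{j+1}$ with probability $2^{-t}+O(\eta)$.

The image of localization at $q_{j+1}$ has index $2^{t-r}|\ker|$ in $H^1_{\rm ur}$. The mean of this index is therefore $1+(2^t-1)2^{-r}+O(\eta)$. Hence
$$\Pr[\text{localization is not surjective}]\le(2^t-1)2^{-r}+O(\eta).\tag{11}$$
By Lemma 4, the conditional mean of $2^{r_{j+1}}$ is at most $(1+O(\eta))2^{r-t}+12$. Iterating, and using $J\eta=o(1)$, we obtain
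$$\mathbb E\bigl[1_{C_{J-s}}2^{r_{J-s}}\bigr]\le(1+o(1))\bigl(2^{s-\ell/20}+24\bigr)\le25.$$

Put $\phi(0)=0$ and $\phi(r)=r+1$ for $r\ge1$, so that $\phi(r)\le2^r$. For $J-s\le j\le J$, let $U_j$ be the event that $C_j$ holds and that $r_{J-s},\dots,r_j$ are all positive.

Suppose $j<J$ and $U_j$ holds. Lemma 4 and (11), with $t=1$, show that the conditional mean of $\phi(r_{j+1})$ is at most $\phi(r_j)-\frac12+O(\eta)$. Therefore
$$\mathbb E[1_{U_{j+1}}\phi(r_{j+1})]\le\mathbb E[1_{U_j}\phi(r_j)]-\tfrac13\Pr[U_j].$$
Summing over the $s$ steps gives
$$\Pr[U_J]\le75/s\le\varepsilon.\tag{12}$$

### Step 5. The last primes give a random matrix

On $\Omega\setminus U_J$ there is a first $j_0\in[J-s,J]$ with $r_{j_0}=0$. Condition on the value of this stopping time, on $q_1,\dots,q_{j_0}$, and on the primes $p_i\ne p_i'$ for $1\le i\le k$. We do not condition on $\Omega$.

This fixes $K$, and $\mathcal S_{j_0}(K)=0$ by Step 3. Put $m=J-j_0\le s$. The remaining primes $b_i=q_{j_0+i}$, for $1\le i\le m$, are still independent and uniform of type 1 in their intervals. If $m=0$, then $\theta(\mathcal S_J(K))=0$. So assume $m\ge1$.

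Let $W=V\otimes\bar\Lambda$, with the diagonal Galois action. Shapiro's lemma gives isomorphisms of $\bar\Lambda$-modules
$$H^1(K,V)=H^1(\mathbb Q,W),\qquad \mathcal H_i:=\bigoplus_{v\mid b_i}H^1(K_v,V)=H^1(\mathbb Q_{b_i},W).$$
An element $\sigma$ of type 1 acts on a suitable $\bar\Lambda$-basis of $W$ by $e_1\mapsto ge_2$ and $e_2\mapsto ge_1$, where $g\in G$ is its image. Take $\sigma$ to be the Frobenius at $b_i$. It follows that both
$$\mathcal H_i^{\rm ur}=W/(\sigma-1)W\qquad\text{and}\qquad\mathcal H_i/\mathcal H_i^{\rm ur}\cong W^\sigma$$
are free of rank one over $\bar\Lambda$.

Drop the conditions defining $\mathcal S_{j_0}(K)$ above any subset of the $b_i$. The resulting group maps injectively to the corresponding sum of the $\mathcal H_i/\mathcal H_i^{\rm ur}$, because $\mathcal S_{j_0}(K)=0$. By (PT) and a dimension count, this map is bijective.

Let $\kappa_i$ generate the group obtained by dropping the conditions above $b_i$ alone. Then $\kappa_1,\dots,\kappa_m$ is a $\bar\Lambda$-basis of the group obtained by dropping them above all the $b_i$. Also choose a generator of each $\mathcal H_i^{\rm ur}$. Make both choices as functions of $b_i$ alone.

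By Lemma 3(iii), $\mathcal H_j$ is the direct sum of $\mathcal H_j^{\rm ur}\cong\bar\Lambda$ and the new local condition at $b_j$. Let $M_{ij}\in\bar\Lambda$ be the unramified component of $\kappa_i$ at $b_j$. It depends only on $b_i$ and $b_j$, and
$$\mathcal S_J(K)\cong\{v\in\bar\Lambda^m:vM=0\}.$$

Let $C_j'$ be the event that $N_{j_0+j}\prod_{i=1}^kp_ip_i'$ is clean. These events decrease with $j$, and they contain $\Omega$.

**Claim.** *Condition on $b_1,\dots,b_{j-1}$ and assume $C'_{j-1}$. Up to multiplication by a common unit, the vector $(M_{ij})_{i<j}$ is within $O(\eta)$ of uniform on $\bar\Lambda^{j-1}$.*

To prove this, represent the $\kappa_i$ with $i<j$ by cocycles $G_{\mathbb Q}\to W$. Together with $K(V)$, they cut out a Galois field $L$ of degree at most $Q$. It is unramified outside the clean integer in $C'_{j-1}$.

On $G_{K(V)}$, the coordinates of these cocycles are the restrictions of the classes $g\kappa_i\in H^1(K,V)$, for $g\in G$ and $i<j$. These classes are independent over $\mathbb F_2$. By Lemma 5, the cocycles map $G_{K(V)}$ onto $W^{j-1}$.

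Let $\sigma$ be uniform among the elements of $\mathrm{Gal}(L/\mathbb Q)$ with a given image of type 1 in $\mathrm{Gal}(K(V)/\mathbb Q)$. Then $(\kappa_i(\sigma))_{i<j}$ is uniform in $W^{j-1}$, and hence in $(W/(\sigma-1)W)^{j-1}\cong\bar\Lambda^{j-1}$. Conjugating $\sigma$, or changing the generator, multiplies this vector by a unit.

For $i<j$, the class $\kappa_i$ is unramified at $b_j$. So the vector is $(M_{ij})_{i<j}$ when $\sigma$ is the Frobenius at $b_j$. The claim now follows from (Eq).

Let $D_j$ be the minor of $M$ with rows $1,\dots,j-1$ and columns $2,\dots,j$, so that $D_1=1$. Expanding along the last column gives
$$D_j=M_{j-1,j}\,D_{j-1}+\sum_{i\le j-2}M_{ij}\,c_{ij}.$$
Here $D_{j-1}$ and the cofactors $c_{ij}$ depend only on $b_1,\dots,b_{j-1}$.

Let $\pi_j:\bar\Lambda\to\mathbb F_2[G_{s-m+j}]$ be the projection. Scaling the last column by a unit does not change $z(\pi_jD_j)$. So the Claim, Lemma 2 and (2) give
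$$\mathbb E[1_{C_j'}\,z(\pi_jD_j)]\le\mathbb E[1_{C'_{j-1}}\,z(\pi_{j-1}D_{j-1})]+\varepsilon/s+O(\eta).$$
Since $z(\pi_1D_1)=0$ and $\pi_m$ is the identity, we conclude that
$$\mathbb E[1_{C_m'}\,\theta(\mathcal S_J(K))]\le\mathbb E[1_{C'_m}\,z(D_m)]\le\varepsilon+o(1).$$
Together with (12), this proves (10), and hence Proposition 7. ∎

## 6. Parity and the proofs of the theorems

Let $w(E)$ be the root number. By Monsky's theorem [Mo], $(-1)^{\rho(E)}=w(E)$ for every elliptic curve over $\mathbb Q$.

**Proof of Theorem A.** Let $E$ be typical. By Proposition 7(a), it suffices to show that the mean of $w(E^d)$ over $d\le H$ has absolute value at most $2\varepsilon+o(1)$. The theorem then follows on rescaling $\varepsilon$.

Conditions 3 and 4 provide a prime $q>R$ with $q\,\|\,\Delta$. Use the boxes of Step 1, and write $d=d'p$ with $p\in\mathcal P_1$. Discard those $d'$ for which $q\mid d'$ or $6\Delta d'$ is not clean. In the second case $d$ is irregular, so we lose at most $2\varepsilon H$ integers in all.

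Fix a remaining $d'$, and let $N_\pm$ be the conductor of $E^{\pm d'}$. For $p\equiv\pm1\pmod4$, the usual twisting formula gives
$$w(E^{d'p})=w(E^{\pm d'})\Bigl(\frac{-N_\pm}{p}\Bigr).$$
Both conductors are exactly divisible by $q$. So $p\mapsto w(E^{d'p})$ is a combination, with coefficients $\pm\frac12$, of four quadratic characters. Each is ramified at $q$ and unramified outside $6\Delta d'$. By (Eq), the mean over $\mathcal P_1$ is $O(\eta)$. ∎

**Proof of Theorem B.** Part 1 is Proposition 7(b), since $\varepsilon$ is arbitrary.

For part 2, let $P\ge3$ be large. By the Chinese remainder theorem, choose $(A_0,B_0)$ with $4A_0^3+27B_0^2$ prime to every $p\le P$. Consider the class
$$(A,B,d)\equiv(A_0,B_0,1)\pmod{M_0},\qquad M_0=2^e\prod_{p\le P}p.$$
The local root number $w_2$ is locally constant on nonsingular equations over $\mathbb Q_2$ (see the tables in [Ri]). Choose $e\ge2$ so that $w_2(E^{\Delta d})$ is constant on this class.

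Suppose that $A,d>0$ and that $\Delta d$ is squarefree. The odd bad primes of $E^{\Delta d}$ are those dividing $\Delta d$. They are at least 5, and the reduction type is $I_0^*$ or $I_1^*$. At each of them the local root number is $\bigl(\frac{-1}p\bigr)$, by [Ro]. As in [BDD], the product collapses:
$$w(E^{\Delta d})=-w_2\prod_{p\mid\Delta d}\Bigl(\frac{-1}p\Bigr)=-w_2\,\chi_4(\Delta d),$$
where $\chi_4$ is the nontrivial character modulo 4. This value is constant on the class.

The triples $(A,B,d)$ and $(A,-B,-d)$ define isomorphic curves. So the class of $(A_0,-B_0,-1)$ has the same $w_2$ and the opposite value of $\chi_4(\Delta d)$. One of the two classes therefore has root number $(-1)^r$ whenever $A,d>0$ and $\Delta d$ is squarefree.

It remains to bound the proportion of triples in this class, with $A>0$, for which $p^2\mid\Delta d$ for some $p$. Let $P'>P$. The primes $P<p\le P'$ contribute $O(1/P)+o(1)$, with an absolute constant, since the local density is $O(p^{-2})$. By (4) and (5), the primes $p>P'$ contribute $O_{M_0}(P'^{-1/2})+o(1)$.

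Letting $X\to\infty$ and then $P'\to\infty$ leaves $O(1/P)$, which is less than $\varepsilon$ for large $P$. Part 1 and Monsky's theorem now give part 2. ∎

## References

[BDD] S. Bettin, C. David, C. Delaunay, *Non-isotrivial elliptic surfaces with non-zero average root number*, J. Number Theory 191 (2018).

[Bo] G. Bortolussi, *Ranks of fibers in random elliptic surfaces*, arXiv:2611.11432.

[BS1] M. Bhargava, A. Shankar, *Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves*, Ann. of Math. 181 (2015).

[BS2] M. Bhargava, A. Shankar, *The average size of the 5-Selmer group of elliptic curves is 6, and the average rank is less than 1*, arXiv:1312.7859.

[BT] A. Burungale, Y. Tian, *A rank-zero 2-converse to the Gross–Zagier and Kolyvagin theorem for elliptic curves with abelian two-division field*, arXiv:2611.11566.

[He] H. Helfgott, *On the behaviour of root numbers in families of elliptic curves*, arXiv:math/0408141.

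[KMR] Z. Klagsbrun, B. Mazur, K. Rubin, *A Markov model for Selmer ranks in families of twists*, Compos. Math. 150 (2014).

[KPS] P. Koymans, C. Pagano, E. Sofos, *Elliptic fibrations and $3\cdot2^k$*, arXiv:2409.02080.

[KS] P. Koymans, A. Smith, *Tamagawa ratios and unbounded Selmer moments*, arXiv:2606.31649.

[LS] R. Lemke Oliver, A. Smith, *Faithful Artin induction and the Chebotarev density theorem*, arXiv:2405.08383.

[Mi] J. S. Milne, *Arithmetic Duality Theorems*, 2nd ed., 2006.

[Mo] P. Monsky, *Generalizing the Birch–Stephens theorem. I. Modular curves*, Math. Z. 221 (1996).

[MR] B. Mazur, K. Rubin, *Ranks of twists of elliptic curves and Hilbert's tenth problem*, Invent. Math. 181 (2010).

[O1] OpenAI, *Goldfeld's analytic density conjecture and the 2-converse for elliptic curves*, preprint, github.com/openai/math, September 2026.

[O2] OpenAI, *Exact Birch–Swinnerton-Dyer formula from low Selmer corank*, preprint, github.com/openai/math, October 2026.

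[Ri] O. Rizzo, *Average root numbers for a nonconstant family of elliptic curves*, Compos. Math. 136 (2003).

[Ro] D. Rohrlich, *Variation of the root number in families of elliptic curves*, Compos. Math. 87 (1993).

[Se] J.-P. Serre, *Quelques applications du théorème de densité de Chebotarev*, Publ. Math. IHÉS 54 (1981).

[Sm1] A. Smith, *The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II*, arXiv:2207.05674 and arXiv:2207.05143.

[Sm2] A. Smith, *The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture*, arXiv:2503.17619.

[Zy] D. Zywina, *On the infinitude of elliptic curves over a number field with prescribed small rank*, arXiv:2602.10865.
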